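\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\IS}{\mathcal{I}}
\newcommand{\vc}{\textsc{Vertex Cover}}
\newcommand{\wsum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\poly}{poly}

\title{Growing a Maximal Independent Set in a Tree Takes\\ $\Theta\big(\sqrt{\log n/\log\log\log n}\big)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the randomized round complexity of finding a maximal independent set, or equivalently a minimal vertex cover, in an $n$-node tree. In the LOCAL model it is $\Theta(\sqrt{\log n/\log\log\log n})$. This improves both the previous lower bound of $\Omega(\sqrt{\log n/\log\log n})$ and the previous upper bound of $O(\sqrt{\log n/\log\log^* n})$. The upper bound comes from an algorithm for all graphs of girth at least five, which takes $O(\log\Delta/\log\log\log\Delta)+\poly(\log\log n)$ rounds when the maximum degree is $\Delta$. It selects many mutually non-adjacent lists of nodes and then grows a random independent set in all of them at once. An entropy argument shows that this dependence on $\Delta$ is optimal, already on trees.
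\end{abstract}

\section{Introduction}

A maximal independent set (MIS) is a set of pairwise non-adjacent nodes to which no further node can be added. Its complement is a minimal vertex cover. The simplest way to find one is to add nodes greedily in a random order. Veldt~\cite{veldt} proved that the resulting cover is an expected 2-approximation for \vc{}. The same procedure drives the \textsc{Pivot} algorithm for correlation clustering~\cite{acn}, and it can be run in $O(\log n)$ parallel rounds~\cite{fn}. Veldt asked whether these connections could lead to unified and faster parallel algorithms. Behind that question is an older one: how many rounds does it take to grow a maximal independent set?

For general graphs the answer is now known up to a factor of $\log\log n$~\cite{abi,luby,ks26}. Trees admit much faster algorithms and have long been the main test case for new techniques~\cite{lw,beps,gha,bgko,ksorder}. For several years the bounds for trees stood at $\Omega(\sqrt{\log n/\log\log n})$ and $O(\sqrt{\log n})$. Khoury and Schild~\cite{ksorder} then showed that the upper bound is not tight, by lowering it to $O(\sqrt{\log n/\log\log^* n})$.

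This paper shows that the lower bound is not tight either, and closes the gap. The randomized complexity of MIS on trees is
\[
\Theta\left(\sqrt{\frac{\log n}{\log\log\log n}}\right)
\]
(Theorem~\ref{thm:trees}). This follows from two results in terms of the maximum degree $\Delta$. Theorem~\ref{thm:upper} gives an algorithm with $O(\log\Delta/\log\log\log\Delta)+\poly(\log\log n)$ rounds for graphs without cycles of length three or four. Theorem~\ref{thm:lower} gives a lower bound with the same dependence on $\Delta$.

The triple logarithm has the same origin in both proofs. A node can afford to avoid a list of candidates containing at most $\poly(\log\Delta)$ of its potential neighbors. An independent set chosen inside such a list is worth about $\log\log\Delta$ ordinary greedy steps. When degrees are irregular, this advantage lets us lower them by a factor of $\poly(\log\log\Delta)$ per round, and no more. The number of rounds is therefore the logarithm of $\Delta$ to that base.

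Finally, we return to \vc{}. Our results show that approximate vertex cover, maximal independent set, and maximal matching have three different complexities on trees.

\section{Background and Related Work}

Let $G=(V,E)$ be a graph with $n$ nodes and maximum degree at most $\Delta$, and let $N(v)$ be the set of neighbors of $v$. For a function $a$ on nodes we write $a(S)=\sum_{v\in S}a(v)$. A set \emph{dominates} $v$ if it contains $v$ or a neighbor of $v$. Logarithms are natural unless a base is shown, and iterated logarithms in asymptotic bounds are taken to be at least $1$.

We work in the LOCAL model. Nodes have distinct $O(\log n)$-bit identifiers and private random bits, and they know $n$ and $\Delta$. In each round, every node may send an arbitrary message to each neighbor. An event holds \emph{with high probability} (w.h.p.) if it has probability at least $1-n^{-c}$, for any desired constant $c$.

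\subsection{The Round Complexity of Maximal Independent Sets}

Luby~\cite{luby} and Alon, Babai, and Itai~\cite{abi} gave $O(\log n)$-round algorithms for all graphs. Kuhn, Moscibroda, and Wattenhofer~\cite{kmw} proved the lower bound
\[
\Omega\left(\min\left\{\frac{\log\Delta}{\log\log\Delta},\ \sqrt{\frac{\log n}{\log\log n}}\right\}\right),
\]
and Balliu, Ghaffari, Kuhn, and Olivetti~\cite{bgko} extended it to trees. Khoury and Schild proved that maximal matching needs $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ rounds on trees~\cite{ksmm}, which gives the same bound for MIS on line graphs. More recently they proved that MIS needs $\Omega(\log n/\log\log n)$ rounds on general graphs~\cite{ks26}. Neither bound holds for MIS on trees.

For trees, Lenzen and Wattenhofer~\cite{lw} achieved $O(\sqrt{\log n}\log\log n)$ rounds. Barenboim, Elkin, Pettie, and Schneider~\cite{beps} improved this to $O(\sqrt{\log n\log\log n})$, and Ghaffari~\cite{gha} to $O(\sqrt{\log n})$. The closest work to ours is the algorithm of Khoury and Schild~\cite{ksorder}. It takes $O(\log\Delta/\log\log^*\Delta)+\poly(\log\log n)$ rounds on graphs of girth at least seven, and it was the first to show that the absence of short cycles allows a sublogarithmic dependence on $\Delta$.

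\subsection{Related Techniques}

Our algorithm adjusts marking probabilities as in Ghaffari's algorithm~\cite{gha}, with the large step size introduced by Bar-Yehuda, Censor-Hillel, Ghaffari, and Schwartzman~\cite{bcgs}. Its sampling routine uses mean-preserving weight updates in the style of Johansson~\cite{joh}. Our bound on the weight lost to truncation is close to an argument of Martinsson and Steiner~\cite{ms}. The new step is to nest two copies of this routine. The algorithm ends with the shattering method of~\cite{beps}. The independence which that method needs is delicate~\cite{ghmn}, so we prove it explicitly.

The lower bound uses a tree whose node types cannot be told apart locally. It is a variant of the constructions in~\cite{kmw,bgko}. Part of Lemma~\ref{lem:edge}, and Lemma~\ref{lem:star}, are versions of the entropy inequalities for local processes on regular trees~\cite{bowen,bs}; see also~\cite{rv} for the density of locally computed independent sets. We prove the versions that we need. The general lower bound of~\cite{ks26} also passes through a bound on occupancy. The new step here is to classify selected nodes by the radius at which their selection first becomes likely.

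\subsection{Subroutines}

We use four known results without proof.
\begin{itemize}
\item[(S1)] An MIS can be found w.h.p.\ in $O(\log\Delta)+\poly(\log\log n)$ rounds~\cite{gha,rg,ghmn}.
\item[(S2)] In any graph, one can find w.h.p.\ in $\poly(\log\log n)$ rounds an independent set that is within distance $O(\log\log n)$ of every node~\cite{gv,sew}.
\item[(S3)] If every component has at most $L$ nodes and identifiers have $O(\log n)$ bits, then in $\poly(\log L)\cdot\log^* n$ deterministic rounds the nodes can be colored with $O(\log L)$ colors so that any two nodes in the same monochromatic component are at distance $\poly(\log L)$ in the graph~\cite{rg,ggr}.
\item[(S4)] In a forest, for any $D\ge\log^8 n$, one can find in $O(\log n/\log D)$ rounds an independent set such that w.h.p.\ the undominated nodes induce a graph of maximum degree at most $D$~\cite[Section 7]{beps}.
\end{itemize}

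\section{The Maximal Independent Set Algorithm for Girth Five}

Throughout this section $G$ has girth at least five. Thus adjacent nodes have no common neighbor, and any two distinct nodes have at most one. By (S1) we may assume that $\Delta$ exceeds any fixed constant.

\subsection{Overview and Sampling Guarantee}

The routine \textsc{Sample} (Algorithm~\ref{alg:sample}) takes $J$ weight functions and produces $J$ random sets in $O(J)$ rounds. No edge joins two different sets, because a node with a neighbor in an earlier set has multiplier zero. The multipliers of the other nodes are raised to compensate, so that $S_j$ resembles an independent sample with probabilities $a_j$.

We use the routine at two levels. The outer call has large weights and produces $J$ lists. An inner call with small weights then grows an independent set in each list. Since the lists are mutually non-adjacent, the inner calls run simultaneously. In this way $J^2$ greedy steps take only $O(J)$ rounds.

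\begin{algorithm}[t]
\caption{$\textsc{Sample}(a_1,\dots,a_J;\varepsilon)$, where $a_j\colon V\to[0,\varepsilon]$}
\label{alg:sample}
\begin{algorithmic}
\State $M_1(u)\gets 1$ for every node $u$
\For{$j=1,\dots,J$, at every node $u$ in parallel}
\State $q_j(u)\gets a_j(u)M_j(u)$ if $M_j(u)\le\varepsilon^{-1/2}$, and $q_j(u)\gets0$ otherwise
\State Toss a coin and join $S_j$ with probability $q_j(u)$
\State $\zeta_j(u)\gets \mathbf 1[u\notin S_j]/(1-q_j(u))$
\State $M_{j+1}(u)\gets M_j(u)\prod_{w\in N(u)}\zeta_j(w)$
\EndFor
\State Return $S_1,\dots,S_J$
\end{algorithmic}
\end{algorithm}

We need guarantees at a node $v$ that do not depend on distant nodes. In a \emph{$v$-perturbed run}, nodes within distance two of $v$ follow the algorithm. Each node $w$ at distance three instead uses a bias $q_j(w)\in[0,1/2]$ chosen by an adversary who has seen the first $j-1$ steps.

\begin{lemma}\label{lem:sample}
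Let $J\sqrt\varepsilon\le\eta\le1/2$. Suppose that $\sum_j a_j(N(u))\le\eta\log(1/\varepsilon)$ for every node $u$ that has a nonzero weight. Then the following hold in every $v$-perturbed run.
\begin{itemize}
\item[(a)] Let $\mathcal J\subseteq\{1,\dots,J\}$, $a=\sum_{j\in\mathcal J}a_j(N(v))>0$, and $W=\sum_{j\in\mathcal J}|S_j\cap N(v)|$. Then
\[
\pr{W<a/2}\le 80\eta+16/a.
\]
\item[(b)] For $u\in N(v)$, any $j$, and any integer $\ell\ge1$,
\[
\pr{u\in S_j\text{ and }|S_j\cap N(u)|\ge\ell}\le a_j(u)\,\frac{(2a_j(N(u)))^\ell}{\ell!}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Given the earlier steps, the factors $\zeta_j(w)$ are independent and have mean one. Hence
\begin{equation}\label{eq:meanone}
\text{any product of factors $\zeta_j(w)$ with distinct pairs $(j,w)$ has mean one.}
\end{equation}
A node $w$ that follows the algorithm has $q_j(w)\le\sqrt\varepsilon$. Any product of its factors over distinct steps is therefore at most
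\begin{equation}\label{eq:onenode}
(1-\sqrt\varepsilon)^{-J}\le(1-\eta)^{-1}\le1+2\eta\le2.
\end{equation}

\paragraph{First moment.}
Let $X=\sum_{j\in\mathcal J}q_j(N(v))$. By~\eqref{eq:meanone}, $\E X\le a$. Fix $u\in N(v)$ with $a_j(u)>0$. Either $M_j(u)=0$, or
\[
0\le\log M_j(u)\le 2\sum_{i<j}\sum_{w\in N(u)}q_i(w)\le2\sum_{i<j}\sum_{w\in N(u)}a_i(w)M_i(w).
\]
Adjacent nodes $u,w$ have no common neighbor, so $\E[M_j(u)M_i(w)]=1$. It follows that
\[
\E\big[M_j(u)\mathbf 1[M_j(u)>\varepsilon^{-1/2}]\big]\le\frac{2\,\E[M_j(u)\log M_j(u)]}{\log(1/\varepsilon)}\le4\eta .
\]
Thus $\E X\ge(1-4\eta)a$.

\paragraph{Second moment.}
For distinct $u,u'\in N(v)$, the only factors shared by $M_j(u)$ and $M_{j'}(u')$ belong to $v$. Remove these from $M_{j'}(u')$. Then~\eqref{eq:meanone} and~\eqref{eq:onenode} give $\E[M_j(u)M_{j'}(u')]\le1+2\eta$. For a single node $u$ we have $\sum_j q_j(u)\le J\sqrt\varepsilon\le1$, so the terms with $u=u'$ contribute at most $\E X\le a$ to $\E X^2$. Hence $\E X^2\le(1+2\eta)a^2+a$, and
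\[
\E(X-a)^2\le10\eta a^2+a.
\]
The difference $W-X$ is a sum of martingale differences, so $\E(W-X)^2\le\E X\le a$. Therefore $\E(W-a)^2\le20\eta a^2+4a$, and Markov's inequality gives (a).

\paragraph{Crowded nodes.}
Let $w_1,\dots,w_\ell$ be distinct neighbors of $u$. The sets $N(u)$ and $N(w_i)\setminus\{u\}$ are pairwise disjoint. Remove the factors belonging to $u$ from each $M_j(w_i)$. By~\eqref{eq:meanone} and~\eqref{eq:onenode},
\[
\pr{u,w_1,\dots,w_\ell\in S_j}=\E\Big[q_j(u)\prod_i q_j(w_i)\Big]\le a_j(u)\prod_i 2a_j(w_i).
\]
Summing over all $\ell$-subsets of $N(u)$ gives (b).
\end{proof}

Call a set of nodes \emph{scattered} if its pairwise distances are at least seven.

\begin{lemma}\label{lem:product}
Let $Q$ be scattered and $\varepsilon\le1/4$. For $v\in Q$, let $F_v$ be an event that is determined by the coins within distance three of $v$ and has probability at most $\beta_v$ in every $v$-perturbed run. In an ordinary run of \textsc{Sample}, all the events $F_v$ occur with probability at most $\prod_{v\in Q}\beta_v$.
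\end{lemma}

\begin{proof}
The \emph{transcript} of $v$ lists the biases and outcomes of all coins within distance three of $v$. It determines the next biases of the nodes within distance two. Define functions $f_v^j$ of the first $j$ steps of this transcript by backward induction. Let $f_v^J$ be the indicator of $F_v$. Let $f_v^{j-1}$ be the supremum of the expectation of $f_v^j$ over all choices of step-$j$ biases at distance three. Then $f_v^0$ is the supremum of $\pr{F_v}$ over all adversaries, so $f_v^0\le\beta_v$.

In an ordinary run, the coins of step $j$ are independent given the past, and different nodes of $Q$ use disjoint sets of coins. The conditional expectation of $\prod_v f_v^j$ therefore factorizes and is at most $\prod_v f_v^{j-1}$. Iterating proves the lemma.
\end{proof}

\subsection{The Algorithm and Its Guarantee for One Batch}

Set
\[
h=\Big\lfloor\big(\tfrac1{10}\log\log\Delta\big)^{1/5}\Big\rfloor,\qquad J=h^4,\qquad R=2^{h^5},\qquad p_{\max}=e^{-R^3}/R .
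\]
We may assume that $h$ is large. Note that $R\le(\log\Delta)^{1/10}$. Let $T$ be the least multiple of $J$ that is at least $1000\lceil\log_h\Delta\rceil$.

Each remaining node $v$ holds a value $p(v)$, initially $p_{\max}/\Delta$. Its \emph{load} is $d(v)=p(N(v))$, computed in the remaining graph. It is \emph{light} if $d(v)\le1$ and \emph{heavy} otherwise. It is \emph{busy} if the values of its light neighbors sum to at least $h^{-2}$. One \emph{update} replaces $p(v)$ by $\min\{hp(v),p_{\max}\}$ at light nodes and by $p(v)/h$ at heavy nodes. Algorithm~\ref{alg:nested} performs $T$ updates in batches of $J$. Nodes are removed only between batches.

\begin{algorithm}[t]
\caption{$\textsc{NestedGreedy}(G)$}
\label{alg:nested}
\begin{algorithmic}
\State $\IS\gets\emptyset$, and $p(v)\gets p_{\max}/\Delta$ for every $v$
\For{each of $T/J$ batches}
\For{$j=1,\dots,J$}
\State $a_j(u)\gets Rp(u)$ if $u$ is light, and $a_j(u)\gets0$ otherwise
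\State Perform one update
\EndFor
\State $(S_1,\dots,S_J)\gets\textsc{Sample}(a_1,\dots,a_J;e^{-R^3})$
\For{$j=1,\dots,J$ in parallel}
\State $L_j\gets\{u\in S_j: |S_j\cap N(u)|<12R\}$
\State $b_j(u)\gets 1/(Rh)$ if $u\in L_j$, and $b_j(u)\gets0$ otherwise
\State $(S_{j,1},\dots,S_{j,J})\gets\textsc{Sample}(b_j,\dots,b_j;1/(Rh))$
\State For each $i$, add to $\IS$ the nodes of $S_{j,i}$ that have no neighbor in $S_{j,i}$
\EndFor
\State Remove all nodes dominated by $\IS$
\EndFor
\State Return $\IS$
\end{algorithmic}
\end{algorithm}

The set $\IS$ is always independent. Indeed, $S_{j,i}\subseteq S_j$, so no edge joins two sets $S_{j,i}$ with different index pairs, and only isolated nodes are taken from each set.

\begin{lemma}\label{lem:batch}
Fix the state at the start of a batch. This determines the number $k_v$ of updates in the batch at which $v$ is busy. A scattered set $Q$ of remaining nodes survives the batch in its entirety with probability at most $\prod_{v\in Q}h^{-k_v/2}$.
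\end{lemma}

\begin{proof}
We may discard the nodes of $Q$ with $k_v=0$.

\paragraph{The outer call.}
Within a batch, each update changes a load by a factor of at most $h$ in either direction. A node $u$ that is light at some point of the batch thus satisfies $\sum_j a_j(N(u))\le JRh^J\le R^2$. So Lemma~\ref{lem:sample} applies with $\eta=1/R$.

Suppose that $v$ is busy at update $j$, so that $a=a_j(N(v))\ge R/h^2$. By part (a), $|S_j\cap N(v)|\ge a/2$ except with probability $(80+16h^2)/R$. If $a_j(u)>0$, then $a_j(N(u))\le R$. Part (b) with $\ell=12R$ therefore gives
\[
\E\,|(S_j\setminus L_j)\cap N(v)|\le a(2e/12)^{12R}\le a/R.
\]
This count is less than $a/4$ except with probability $4/R$. Let $O_v$ be the event that $|L_j\cap N(v)|<R/(4h^2)$ for some update $j$ at which $v$ is busy. In every $v$-perturbed run, $O_v$ has probability at most $\beta:=100h^6/R$.

\paragraph{The inner calls.}
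Fix the lists. A node $u\in L_j$ has $b_j(N(u))\le12/h$, and $12J/h\le h^{-1}\log(Rh)$. So Lemma~\ref{lem:sample} applies with $\eta=1/h$.

Suppose that $O_v$ does not occur and that $v$ is busy at update $j$. Then $a=Jb_j(N(v))\ge h/4$. By part (a), there are at least $a/2$ pairs $(i,u)$ with $u\in S_{j,i}\cap N(v)$, except with probability $144/h$. By part (b) with $\ell=1$, the expected number of these pairs in which $u$ has a neighbor in $S_{j,i}$ is at most $24a/h$. This number is less than $a/2$ except with probability $48/h$. Thus, even in a $v$-perturbed run, the $j$th inner call fails to add a neighbor of $v$ to $\IS$ with probability at most $200/h$.

\paragraph{Combining the bounds.}
Given the lists, the inner calls are independent. Apply Lemma~\ref{lem:product} to the outer call and to each inner call, and sum over the set $Q'$ of nodes for which $O_v$ occurs. The probability that $Q$ survives is at most
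\[
\sum_{Q'\subseteq Q}\beta^{|Q'|}\prod_{v\in Q\setminus Q'}(200/h)^{k_v}=\prod_{v\in Q}\big(\beta+(200/h)^{k_v}\big).
\]
Since $1\le k_v\le h^4$ and $R=2^{h^5}$, both $\beta$ and $(200/h)^{k_v}$ are at most $\frac12h^{-k_v/2}$.
\end{proof}

\subsection{Runtime Guarantee}

\begin{theorem}\label{thm:upper}
In a graph of girth at least five, an MIS can be found w.h.p.\ in
\[
O\left(\frac{\log\Delta}{\log\log\log\Delta}\right)+\poly(\log\log n)
\]
rounds.
\end{theorem}

\begin{proof}
A batch takes $O(J)$ rounds, so \textsc{NestedGreedy} takes $O(T)=O(\log\Delta/\log\log\log\Delta)$ rounds. Let $Z$ be the set of surviving nodes that were busy at least $T/20$ times, and let $U$ contain the other survivors. We extend $\IS$ first over $U$ and then over $Z$.

\paragraph{The set $U$ induces small degrees.}
Fix $v\in U$ and consider
\[
\phi=\tfrac12+\log_h\max\{d(v),h^{-1/2}\}\ge0.
\]
Initially $\phi=0$. An update raises $\phi$ by at most one, and removing nodes cannot raise it. If $v$ is not busy, its next load is at most $(1+d(v))/h$. In that case $\phi$ becomes zero if $v$ is light, and falls by at least $1/2$ if $v$ is heavy. Consequently $v$ is heavy at most three times as often as it is busy, which is fewer than $3T/20$ times.

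Next consider the nonnegative integer $\lceil\log_h(p_{\max}/p(v))\rceil$. It starts at $\lceil\log_h\Delta\rceil$, rises by one when $v$ is heavy, and falls by one when $v$ is light with $p(v)<p_{\max}$. So $v$ is light with $p(v)=p_{\max}$ at all but at most $6T/20+\lceil\log_h\Delta\rceil<T/2$ updates.

Any two nodes of $U$ are therefore in this state simultaneously at some update. A light node has at most $1/p_{\max}$ neighbors of value $p_{\max}$. Hence $G[U]$ has maximum degree at most $T/p_{\max}=\exp(O(\log^{3/10}\Delta))$, and (S1) finds an MIS of $G[U]$ within the claimed time.

\paragraph{The set $Z$ is shattered.}
Let $Q$ be scattered in $G$. By Lemma~\ref{lem:batch}, the product of the indicator that $Q$ has survived and $h^{K/2}$ is a supermartingale, where $K$ is the total number of busy updates of its nodes so far. Therefore
\[
\pr{Q\subseteq Z}\le h^{-T|Q|/40}\le\Delta^{-25|Q|}.
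\]
Call a set \emph{linked} if it is connected when nodes at distance at most $18$ are joined. There are at most $n(e\Delta^{19})^L$ linked sets of size $L$. For a suitable $L=O(\log n)$, w.h.p.\ $Z$ contains no scattered linked set of size $L$, and hence none of larger size.

Let $G'$ be the graph on $Z$ that joins nodes at distance at most six in $G$. A maximal independent set of a component of $G'$ is scattered and linked. Every independent set of $G'$ thus has fewer than $L$ nodes in each component. Apply (S2) to $G'$, and assign each node of $Z$ to a nearest selected node in $G'$. This gives clusters of radius $O(\log\log n)$, with fewer than $L$ clusters in each component. Apply (S3) to the adjacency graph of the clusters and process the colors in order. Each monochromatic component gathers its undominated nodes and adds an MIS of them to $\IS$. All of this takes $\poly(\log\log n)$ rounds.
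\end{proof}

\section{A Matching Lower Bound on Trees}

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$ and $\Delta$. For every randomized LOCAL algorithm that runs for at most
\[
c\min\left\{\frac{\log\Delta}{\log\log\log\Delta},\ \sqrt{\frac{\log n}{\log\log\log n}}\right\}
\]
rounds, there is an $n$-node tree of maximum degree at most $\Delta$, with identifiers in $\{1,\dots,n^3\}$, on which it outputs an MIS with probability at most $1/n$.
\end{theorem}

We construct a tree with node types $0,\dots,k$. After $k/2$ rounds, a node of type $0$ can have only $O(k)$ selected neighbors in expectation. These neighbors are selected almost independently, so the node is undominated with probability $e^{-O(k)}$.

\subsection{The Hard Tree}

Let $k$ be sufficiently large, and set
\[
y=\lceil\log k\rceil,\qquad\delta=4y^2,\qquad r=\lfloor k/2\rfloor.
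\]
Let $\mathcal T$ be the infinite tree in which a node of type $i\in\{0,\dots,k\}$ has exactly $D_{ij}$ neighbors of type $j$, where
\begin{align*}
D_{ij}&=\delta^j-\delta^{j-1}\quad\text{and}\quad D_{ji}=2^{i-j}D_{ij} &&\text{if } j\ge i+2,\\
D_{ij}&=0 &&\text{if } |i-j|=1,\\
D_{ii}&=\delta^{i+1}-\textstyle\sum_{j<i}D_{ij}.
\end{align*}
These numbers are integers because $4$ divides $\delta$. The maximum degree is $\delta^{k+1}$, and
\begin{equation}\label{eq:degrees}
D_{ii}\ge\delta^{i+1}/2,\qquad 2^iD_{ij}=2^jD_{ji},\qquad \sum_{\ell\le j}D_{i\ell}=\delta^j\quad\text{for } i<j\le k.
\end{equation}

\begin{lemma}\label{lem:views}
The radius-$r$ balls around nodes of types $0,\dots,k-r$ are isomorphic as rooted trees without types.
\end{lemma}

\begin{proof}
Take a node of type $i$ with a designated parent of type $i'$. We claim that its depth-$s$ subtree depends only on $\max\{i,k-s\}$ and $\max\{i',k-s+1\}$. This is clear for $s=0$.

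For $s\ge1$, group its neighbors by the value $\max\{\ell,k-s+1\}$, where $\ell$ is the neighbor's type. If $i\le k-s$, the lowest group has $\delta^{k-s+1}$ members by~\eqref{eq:degrees}, and each higher group $\ell$ has $\delta^\ell-\delta^{\ell-1}$ members. So the group sizes depend only on $\max\{i,k-s\}$. The group of the parent is given. By induction, the depth-$(s-1)$ subtree of a child depends only on its group and on $\max\{i,k-s+2\}$. This proves the claim. The same step without a parent, for $s=r$, proves the lemma.
\end{proof}

Give the nodes of $\mathcal T$ independent, identically distributed labels from a finite set. Let $V_v^s$ be the collection of labels within distance $s$ of $v$, with $V_v^{-1}$ empty. A random set $A$ is \emph{local} if the indicator $A_v$ of $v\in A$ is a function of $V_v^r$, by a rule that is invariant under type-preserving automorphisms. Probabilities and entropies associated with a node or an ordered edge then depend only on the types involved. For such quantities write
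\[
\wsum_v f(v)=\sum_i2^if(i),\qquad \wsum_{(v,u)}f(v,u)=\sum_{i,j}2^iD_{ij}f(i,j).
\]
By~\eqref{eq:degrees}, edges can be counted from either end, as in a finite graph:
\begin{equation}\label{eq:count}
\wsum_{(v,u)}f(v,u)=\wsum_v\sum_{u\in N(v)}f(v,u)=\wsum_u\sum_{v\in N(u)}f(v,u).
\end{equation}

\subsection{Two Entropy Inequalities}

We write $\Ent$ for entropy and $\MI$ for mutual information. A bit of mean $p$ has entropy at most $p\log(e/p)$, and this bound is increasing on $(0,1]$. If $X_1,\dots,X_m$ are independent given $C$, then
\begin{equation}\label{eq:super}
\sum_i\MI(B;X_i\mid C)\le\MI(B;X_1,\dots,X_m\mid C).
\end{equation}
For a local set $A$ and $0\le t\le r$, define
\[
\Phi_t(A)=\wsum_v\Big(\Ent(A_v\mid V_v^t)+k^{-3}\,\Ent(A_v)\Big).
\]

The first inequality concerns two sets that avoid each other. While membership in both is still unlikely, little of the avoidance can be arranged. The rest must be paid for with the entropy that remains afterwards.

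\begin{lemma}\label{lem:edge}
Let $A$ and $B$ be local sets such that no edge ever joins a node of $A$ to a node of $B$. Let $0\le t\le r$. Suppose that $\pr{v\in A\mid V_v^s}\le k^{-4}$ and $\pr{v\in B\mid V_v^s}\le k^{-4}$ for every $v$ and every $0\le s<t$. Then
\[
\wsum_{(v,u)}\pr{v\in A}\pr{u\in B}\le2\Phi_t(A)+2\Phi_t(B).
\]
\end{lemma}

\begin{proof}
Fix an ordered edge $(v,u)$, and let $E^s=(V_v^s,V_u^s)$. Both $V_v^{s+1}$ and $V_u^{s+1}$ contain $E^s$. Their additional labels lie on opposite sides of the edge, so they are independent given $E^s$. Put
\begin{gather*}
x_s=\pr{v\in A\mid V_v^s},\qquad z_s=\pr{u\in B\mid V_u^s},\qquad C_s=\E[x_sz_s],\\
\gamma_s=\MI(A_v;V_u^s\mid V_v^s)+\MI(B_u;V_v^s\mid V_u^s).
\end{gather*}
Then $C_0=\pr{v\in A}\pr{u\in B}$.

\paragraph{Radii below $t$.}
Let $s<t$, $\hat x=\pr{v\in A\mid E^s}$, and $\hat z=\pr{u\in B\mid E^s}$. Conditional independence gives $C_{s+1}=\E[\hat x\hat z]$. With $\alpha=\max\{x_s-\hat x,0\}$ and $\alpha'=\max\{z_s-\hat z,0\}$, we have
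\[
\hat x\hat z\ge x_sz_s-z_s\alpha-x_s\alpha'.
\]
Since $z_s\le k^{-4}$, the arithmetic--geometric mean inequality gives
\[
z_s\alpha\le\frac{k^3x_sz_s^2}{2}+\frac{\alpha^2}{2k^3x_s}\le\frac{x_sz_s}{2k}+k^{-3}\,\frac{\alpha^2}{2x_s},
\]
where $\alpha=0$ and the last term is read as zero if $x_s=0$. The relative entropy of a bit of mean $\hat x$ with respect to a bit of mean $x_s$ is at least $\alpha^2/(2x_s)$. Its expectation is $\MI(A_v;V_u^s\mid V_v^s)$. Treating $x_s\alpha'$ in the same way, we obtain $C_{s+1}\ge(1-1/k)C_s-k^{-3}\gamma_s$. Since $t\le k/2$,
\begin{equation}\label{eq:early}
C_t\ge\tfrac12C_0-k^{-3}\sum_{s<t}\gamma_s.
\end{equation}

\paragraph{Radii from $t$ onward.}
Let
\[
K_s=\Ent(A_v\mid V_v^s)+\Ent(B_u\mid V_u^s)-\Ent(A_v,B_u\mid E^s).
\]
This is the expected relative entropy of the law of $(A_v,B_u)$ given $E^s$ with respect to independent bits of means $x_s$ and $z_s$. The former law gives no mass to $(1,1)$. Hence $K_s\ge\E[-\log(1-x_sz_s)]\ge C_s$.

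By definition, $K_s=\gamma_s+\MI(A_v;B_u\mid E^s)$. Moreover,
\[
\MI(A_v;B_u\mid E^s)\le\MI(A_v,V_v^{s+1};B_u,V_u^{s+1}\mid E^s)=K_{s+1},
\]
where the equality uses the chain rule and conditional independence. As $K_r=0$, it follows that
\begin{equation}\label{eq:late}
C_t\le\sum_{s\ge t}\gamma_s.
\end{equation}

\paragraph{Summing over edges.}
Given $V_v^s$, the collections $V_u^s$ for $u\in N(v)$ are independent, and all are contained in $V_v^{s+1}$. By~\eqref{eq:super},
\[
\sum_{u\in N(v)}\MI(A_v;V_u^s\mid V_v^s)\le\Ent(A_v\mid V_v^s)-\Ent(A_v\mid V_v^{s+1}).
\]
The right side sums to $\Ent(A_v\mid V_v^t)$ over $s\ge t$, and to at most $\Ent(A_v)$ over $s<t$. The same holds for $B$. Combining~\eqref{eq:early} with~\eqref{eq:late} and summing by~\eqref{eq:count} proves the lemma.
\end{proof}

The second inequality says that a sparse local set looks independent on a neighborhood. The \emph{total correlation} of a family of random variables is the sum of their entropies minus their joint entropy. It equals the relative entropy of their joint law with respect to the product of their marginals. In particular it is nonnegative, and it cannot increase when a function is applied to each variable.

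\begin{lemma}\label{lem:star}
Let $A$ be local, and let $\Gamma(v)$ be the total correlation of $A_{N(v)}=(A_u)_{u\in N(v)}$. Then
\[
\wsum_v\Gamma(v)\le2\wsum_u\Ent(A_u).
\]
\end{lemma}

\begin{proof}
Fix $v$. For $s\ge-1$ let
\[
K_s=\sum_{u\in N(v)}\Ent(A_u\mid V_u^s)-\Ent(A_{N(v)}\mid V_v^{s+1}).
\]
Then $\Gamma(v)\le K_{-1}$ and $K_r=0$. Since $V_u^s$ is contained in $V_v^{s+1}$,
\[
K_s=\sum_{u\in N(v)}\MI(A_u;V_v^{s+1}\mid V_u^s)+\Gamma_s,
\]
where $\Gamma_s$ is the total correlation of $A_{N(v)}$ conditioned on $V_v^{s+1}$.

Let $X_u$ consist of the labels at distance exactly $s+2$ from $v$ in the branch through $u$. These collections are independent given $V_v^{s+1}$. Bounding $\Gamma_s$ by the conditional total correlation of the pairs $(A_u,X_u)$ gives
\[
\Gamma_s\le\sum_{u\in N(v)}\Ent(A_u\mid X_u,V_v^{s+1})-\Ent(A_{N(v)}\mid V_v^{s+2})\le K_{s+1},
\]
because $(X_u,V_v^{s+1})$ contains $V_u^{s+1}$. Therefore
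\[
\Gamma(v)\le\sum_{s\ge-1}\sum_{u\in N(v)}\MI(A_u;V_v^{s+1}\mid V_u^s).
\]
Now fix $u$. The labels of $V_v^{s+1}$ outside $V_u^s$ lie in the branch through $v$, within distance $s+2$ of $u$. By~\eqref{eq:super},
\[
\sum_{v\in N(u)}\MI(A_u;V_v^{s+1}\mid V_u^s)\le\Ent(A_u\mid V_u^s)-\Ent(A_u\mid V_u^{s+2}).
\]
This sums over $s$ to at most $2\Ent(A_u)$, and~\eqref{eq:count} completes the proof.
\end{proof}

\subsection{Counting Selected Neighbors}

\begin{lemma}\label{lem:mass}
Let $\IS$ be a local set that is always independent, and let $\pi_j$ be the probability that a node of type $j$ belongs to it. Then
\[
\pi_j\le k\delta^{-j}\quad\text{for every } j,\qquad\text{and}\qquad\sum_{j=0}^k\delta^j\pi_j\le105k.
\]
\end{lemma}

\begin{proof}
Let $\tau(v)$ be the least $s\ge0$ with $\pr{v\in\IS\mid V_v^s}\ge k^{-4}$, or infinity if there is none. Every $v\in\IS$ has $\tau(v)\le r$. For each \emph{cell} $(j,t)$ with $0\le j\le k$ and $0\le t\le r$, let $A^{j,t}$ be the local set of type-$j$ nodes $v\in\IS$ with $\tau(v)=t$. Let $\mu_{j,t}$ be the probability that a type-$j$ node lies in $A^{j,t}$. The \emph{mass} of the cell is $m_{j,t}=\delta^j\mu_{j,t}$. The total mass is $\sum_j\delta^j\pi_j$.

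Any local subset of $\{v\in\IS:\tau(v)\ge t\}$ satisfies the probability hypothesis of Lemma~\ref{lem:edge}. Indeed, for $s<t$, either $\pr{v\in\IS\mid V_v^s}<k^{-4}$, or $V_v^s$ already shows that $\tau(v)<t$.

Call a cell \emph{large} if its mass is at least $1/k$. Fix a large cell and write $A=A^{j,t}$ and $\mu=\mu_{j,t}$. The probability $\pr{v\in A\mid V_v^t}$ is either zero or at least $k^{-4}$. For $v$ of type $j$ this gives
\[
\Ent(A_v\mid V_v^t)\le\mu\log(ek^4)\le5y\mu.
\]
Also $\Ent(A_v)\le\mu\log(ek\delta^k)\le k^2\mu$. Hence
\begin{equation}\label{eq:phi}
\Phi_t(A)\le6y\,2^j\mu.
\end{equation}

\paragraph{One cell.}
Lemma~\ref{lem:edge} with $B=A$ gives $2^jD_{jj}\mu^2\le24y\,2^j\mu$. By~\eqref{eq:degrees},
\begin{equation}\label{eq:cell}
m_{j,t}\le48y/\delta=12/y.
\end{equation}
This also holds for cells that are not large. Summing over $t$ gives $\pi_j\le k\delta^{-j}$.

\paragraph{A quadrant of cells.}
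Now let $B$ consist of the nodes $u\in\IS$ of type at least $j+y$ with $\tau(u)\ge t$. For $u$ of type $\ell\ge j+y$, the bound on $\pi_\ell$ gives $\Ent(B_u)\le k^3\delta^{-\ell}$. Since $(\delta/2)^y\ge k^5$,
\[
\Phi_t(B)\le2k^3\sum_{\ell\ge j+y}(2/\delta)^\ell\le4k^3(2/\delta)^{j+y}\le(2/\delta)^j/k\le2^j\mu .
\]
Apply Lemma~\ref{lem:edge} to $A$ and $B$, and use~\eqref{eq:phi} and $D_{j\ell}\ge\delta^\ell/2$. After dividing by $2^j\mu$, we find that every large cell $(j,t)$ satisfies
\begin{equation}\label{eq:quadrant}
\sum_{\ell\ge j+y}\ \sum_{s\ge t}m_{\ell,s}\le4(6y+1)\le28y.
\end{equation}

\paragraph{Total mass.}
Group the cells into boxes indexed by $(\lfloor j/y\rfloor,\lfloor t/y\rfloor)$. By~\eqref{eq:cell}, each box has mass at most $12y$. Group the boxes into diagonals according to the difference of their two indices. There are at most $2k/y$ diagonals.

On one diagonal, let $(a,b)$ be the first box containing a large cell. All boxes $(a+i,b+i)$ with $i\ge2$ lie in the quadrant~\eqref{eq:quadrant} of that cell. The large cells on this diagonal thus have mass at most $2\cdot12y+28y=52y$. So all large cells together have mass at most $104k$. The other cells have mass at most $(k+1)(r+1)/k\le k$.
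\end{proof}

\begin{lemma}\label{lem:miss}
Suppose that $\IS$ is always independent, and that membership of a node in $\IS$ depends only on the isomorphism class of its labeled radius-$r$ ball, without types. Then a node $v$ of type $0$ is undominated with probability at least $e^{-213k}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:views}, $\pi_0=\dots=\pi_{k-r}$. Lemma~\ref{lem:mass} then gives $\pi_j\le k\delta^{-k/2}$ for every $j$. It also shows that the expected number of neighbors of $v$ in $\IS$ is
\[
\sum_jD_{0j}\pi_j\le\delta\pi_0+105k\le106k.
\]
If these neighbors were selected independently, then none would be selected with probability at least $e^{-212k}$. By Lemma~\ref{lem:star},
\[
\Gamma(v)\le2\sum_{j=0}^k2^j\,k^3\delta^{-k/2}\le\delta^{-k/3}.
\]
By Pinsker's inequality, the joint law of the neighbors is within total variation distance $\delta^{-k/6}$ of the independent law. So $v$ is undominated with probability at least $e^{-212k}-\delta^{-k/6}-\pi_0$. Since $\delta\to\infty$ with $k$, this is at least $e^{-213k}$.
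\end{proof}

\subsection{Passing to Finite Trees}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose the largest $k$ such that $\delta^{k+1}\le\Delta$ and $\delta^{(k+1)(k+6)}\le n$. Since $\log\delta=\Theta(\log\log k)$,
\[
k=\Theta\left(\min\left\{\frac{\log\Delta}{\log\log\log\Delta},\ \sqrt{\frac{\log n}{\log\log\log n}}\right\}\right).
\]
Consider an algorithm with at most $r-2$ rounds. We may assume that each node uses finitely many random bits, at the cost of an arbitrarily small change in success probability.

Let the label of a node consist of its random bits and a uniform identifier from $\{1,\dots,n^3\}$. Order the ports of each node by the identifiers of its neighbors. The output at a node is then a function of its labeled ball of radius $r-1$. We take the output to be ``not selected'' if that ball contains a repeated identifier or the output is undefined. Let $\IS$ be the set of selected nodes with no selected neighbor. On $\mathcal T$, this rule satisfies the hypothesis of Lemma~\ref{lem:miss}.

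The radius-$(r+2)$ ball around a node of type $0$ has at most $\delta^{(k+1)(r+3)}\le\sqrt n$ nodes. Take $\lfloor\sqrt n\rfloor$ disjoint copies, and join one leaf of each along a path. Add further nodes to that path to obtain a tree with exactly $n$ nodes and maximum degree at most $\Delta$.

Whether $\IS$ dominates the center of a copy depends only on the labeled ball of radius $r+1$ around it. By Lemma~\ref{lem:miss} and independence, all centers are dominated with probability at most
\[
\exp\big(-e^{-213k}\lfloor\sqrt n\rfloor\big)\le\exp(-n^{1/3}),
\]
since $k=O(\sqrt{\log n})$. If the identifiers are distinct and the algorithm outputs an MIS, then $\IS$ equals that output and dominates all centers. The identifiers are distinct with probability at least $1/2$. So for some assignment of distinct identifiers, the algorithm succeeds with probability at most $2\exp(-n^{1/3})<1/n$.
\end{proof}

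\section{Consequences for Trees and Vertex Cover}

\begin{theorem}\label{thm:trees}
The randomized LOCAL complexity of finding a maximal independent set, or a minimal vertex cover, in an $n$-node tree is $\Theta(\sqrt{\log n/\log\log\log n})$.
\end{theorem}

\begin{proof}
The lower bound is Theorem~\ref{thm:lower} with $\Delta=n$. For the upper bound, let
\[
D=\exp\big(\sqrt{\log n\cdot\log\log\log n}\big).
\]
Apply (S4), and then apply Theorem~\ref{thm:upper} to the undominated nodes. The number of rounds is
\[
O\left(\frac{\log n}{\log D}+\frac{\log D}{\log\log\log D}\right)+\poly(\log\log n)=O\left(\sqrt{\frac{\log n}{\log\log\log n}}\right).\qedhere
\]
\end{proof}

A small vertex cover can be built by an approximation algorithm such as local ratio, by growing an MIS as in~\cite{veldt}, or by growing a maximal matching. All three approaches take linear time sequentially on unweighted graphs. Their round complexities differ.

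\begin{corollary}\label{cor:three}
There is a constant $C$ such that, on trees with $(\log\log n)^C\le\log\Delta\le\sqrt{\log n}$:
\begin{enumerate}
\item a $(2+\varepsilon)$-approximate weighted vertex cover takes $O(\log\Delta/\log\log\Delta)$ rounds, for fixed $\varepsilon>0$;
\item a maximal independent set takes $\Theta(\log\Delta/\log\log\log\Delta)$ rounds;
\item a maximal matching takes $\Theta(\log\Delta)$ rounds.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement is due to Bar-Yehuda, Censor-Hillel, and Schwartzman~\cite{bcs}. The third combines~\cite{beps} and~\cite{ksmm}. The second follows from Theorems~\ref{thm:upper} and~\ref{thm:lower}.
\end{proof}

This limits the unification proposed in~\cite{veldt}, as far as the LOCAL model is concerned. Even on trees, an algorithm that obtains its cover as the complement of an MIS cannot match the round complexity of the best $(2+\varepsilon)$-approximation.

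\section{Conclusions and Discussion}

We have determined the randomized complexity of MIS on trees up to a constant factor. We have also determined its dependence on $\Delta$ for graphs of girth at least five, in the range of degrees given in Corollary~\ref{cor:three}. The results are asymptotic, and the thresholds above which our estimates apply are far beyond practical sizes. We make no claim about the size of the cover returned by \textsc{NestedGreedy}.

We do not close the gap between $\Omega(\log n/\log\log n)$ and $O(\log n)$ for general graphs. Theorem~\ref{thm:upper} gives $o(\log n)$ rounds whenever the girth is at least five. Its dependence on $\Delta$ cannot extend to all graphs, because of the lower bound for line graphs~\cite{ksmm}. There, a single list can exclude the entire neighborhood of a node from all later lists. A general $o(\log n)$-round algorithm would need a different way to handle such dense neighborhoods.

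\end{document}
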